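# The flag lower bound theorem, via operator-valued half-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every flag normal $(d-1)$-pseudomanifold with $d\ge4$ satisfies
$$f_1\ \ge\ (2d-3)f_0-2d(d-2)(1-b_1),$$
where $b_1$ is the first Betti number over any field. The bound is sharp. In particular, Gal's conjectured inequality $\gamma_2\ge0$ holds for flag spheres of every dimension; it was known up to dimension four. We also show that the Singer conjecture for right-angled Coxeter groups implies all of Gal's inequalities, and we prove all of them unconditionally for simplicial hyperplane arrangements.

## 1. Introduction

A simplicial complex is *flag* if its faces are the cliques of its graph. We write $f_i$ for the number of $i$-dimensional faces. A *normal $(d-1)$-pseudomanifold* is a pure $(d-1)$-dimensional complex in which every $(d-2)$-face lies in exactly two facets, and every face of dimension at most $d-3$, including $\emptyset$, has a connected link. Homology spheres and connected closed manifolds are examples.

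The $\gamma$-vector of a homology $(d-1)$-sphere is defined by
$$h(t)=\sum_{F}t^{|F|}(1-t)^{d-|F|}=\sum_i\gamma_i\,t^i(1+t)^{d-2i}.\tag{1}$$
In particular,
$$\gamma_2=f_1-(2d-3)f_0+2d(d-2),$$
and we take this as the definition of $\gamma_2$ for pseudomanifolds. Gal [G] conjectured that flag homology spheres have $\gamma_i\ge0$ for all $i$. The case $i=2$ is the flag analogue of the Lower Bound Theorem. Nevo [N] reduced his conjectured lower bounds on all face numbers of flag spheres to it.

### Previous results

- Davis and Okun [DO] proved $\gamma_2\ge0$ for flag 3-spheres using $\ell^2$-homology. The case of 4-spheres follows by summing over vertex links [G].
- In general dimension, the best bound I know is due to Novik and Zheng [NZ], improving on Chudnovsky and Nevo [CN]. It states that flag normal pseudomanifolds satisfy $f_1\ge(d+\frac12-\delta(d))f_0-\binom{d+1}2$, where $\delta(d)\to0$. The conjectured coefficient of $f_0$ is $2d-3$.
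- Basak, Ghosh and Gupta [BGG] verified $\gamma_2\ge0$ for flag normal pseudomanifolds with at most $2d+5$ vertices.
- Bibby et al. [B+] conjectured $\gamma_2\ge16\,b_1$ for flag 3-manifolds and showed that this would be sharp.
- Gal's full conjecture is known for special classes, including barycentric subdivisions [Kar] and restrictions of reflection arrangements [D+]. Leung and Reiner [LR] obtained $\gamma_{d/2}\ge0$ for rational simple polytopes with locally convex normal fan.

### New results

**Theorem 1.** Let $d\ge4$, let $k$ be a field, and let $\Delta$ be a flag normal $(d-1)$-pseudomanifold. Then
$$\gamma_2(\Delta)\ \ge\ 2d(d-2)\,\dim_kH_1(\Delta;k).$$
For every $d\ge4$ and every value of the Betti number, some flag manifold attains equality.

Let $J(d,n)$ be the join of a cycle of length $n-2d+4$ with $d-2$ copies of $S^0$.

**Corollary 2.** A flag normal $(d-1)$-pseudomanifold with $n$ vertices, $d\ge2$, has at least as many $i$-faces as $J(d,n)$, for every $i$.

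For a flag complex $L$, let $W_L$ be its right-angled Coxeter group. The Singer conjecture for these groups [DO, §8.1] says that $b_i^{(2)}(W_L)=0$ for $2i\ne m$ whenever $L$ is a flag homology $(m-1)$-sphere. It is known to imply $\gamma_{d/2}\ge0$, which is the Charney–Davis conjecture.

**Theorem 3.** Let $\Delta$ be a flag homology $(d-1)$-sphere and let $1\le r\le d/2$. Suppose that $b_i^{(2)}(W_{\operatorname{lk}G})=0$ for all faces $G$ and all $i<r$ with $2i\ne d-|G|$. Then $\gamma_r(\Delta)\ge0$. Hence the Singer conjecture for right-angled Coxeter groups implies Gal's conjecture.

**Theorem 4.** Gal's conjecture holds for the sphere of every real simplicial hyperplane arrangement.

I do not prove $\gamma_i\ge0$ for $i\ge3$ in general, nor the description of the case $\gamma_2=0$ conjectured in [LN].

### The method

Bastidas, Hohlweg and Saliola [BHS] keep only those faces of a simplicial arrangement that lie in a generic half-space. The reversed $h$-polynomial of this half is their primitive Eulerian polynomial. For sharp arrangements they show that the half is an upper set of the weak order. It is therefore shellable, which explains why the coefficients are nonnegative.

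Our construction for an arbitrary flag complex resembles theirs. A random half-space contains a given vertex with probability $1/2$. If it contained each face $F$ with probability $2^{-|F|}$, the expected $h$-polynomial of the half would encode the $\gamma$-vector, by (3) below. This would force all edges to subtend right angles.

Our analogue of the event that $v$ lies in the half-space is a half-dimensional subspace $V_v$ of a generic Clifford algebra. The analogue of shellability is a vanishing theorem, and Boij–Söderberg theory turns the vanishing into positivity.

The chain complexes we use are finite-dimensional analogues of those in [DO]. The vanishing theorem is modelled on the rigidity arguments of Kalai [Kal], Whiteley [W] and Fogelsanger [F]. Avramidi, Okun and Schreve [AOS] recently used edge contractions to prove the corresponding $L^2$ vanishing for flag 2-spheres.

## 2. From vanishing to inequalities

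Let $\Delta$ be a $(d-1)$-dimensional complex with vertex set $N$. A *subspace system* consists of a nonzero finite-dimensional vector space $V=V_\emptyset$ over a field $K$ and subspaces $V_F$ for $F\in\Delta$, with $V_F\subseteq V_G$ whenever $G\subseteq F$.

For $G\in\Delta$ put
$$C_i(G)=\bigoplus_{J\in\operatorname{lk}G,\ |J|=i}V_{G\cup J}.$$
The inclusions, with the usual simplicial signs, make this a chain complex. Denote its homology by $H_i(G)$. Note that $i$ counts vertices, not dimension. Define
$$\beta_{ij}=\sum_{|G|=d-j}\dim H_i(G),\qquad \Phi(y)=\sum_{F\in\Delta}\dim V_F\cdot y^{d-|F|}(1-y)^{|F|}.$$
The table $\beta$ is supported in $0\le j\le d$. The next lemma is a version with coefficients of the dual Hochster formula of [ER].

**Lemma 2.1.** The table $\beta$ is the Betti table of a finitely generated graded module over a polynomial ring, and $\sum_{i,j}(-1)^i\beta_{ij}y^j=\Phi(y)$.

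*Proof.* Let $S=K[x_v:v\in N]$, and let $M\subseteq S\otimes V$ be the submodule generated by the spaces $\big(\prod_{v\notin F}x_v\big)\otimes V_F$. For $a\in\mathbb N^N$ let $Z=\{v:a_v=0\}$. Then $M_a=V_Z$ if $Z\in\Delta$, and $M_a=0$ otherwise.

Compute $\operatorname{Tor}^S(M,K)$ with the Koszul complex. Its part of multidegree $a$ is $\bigoplus_{J\subseteq N\setminus Z}M_{a-\mathbf 1_J}$. If some $a_v\ge2$, this is the mapping cone of the isomorphism given by $x_v$, so it is acyclic. If $a=\mathbf 1_{N\setminus G}$, it is $C_*(G)$ when $G\in\Delta$, and zero otherwise. Shifting degrees by $|N|-d$ proves the first claim.

Taking Euler characteristics gives
$$\sum_{i,j}(-1)^i\beta_{ij}y^j=\sum_{G\subseteq F\in\Delta}(-1)^{|F|-|G|}\dim V_F\cdot y^{d-|G|}=\Phi(y).\qquad\square$$

For integers $e_0<\dots<e_s$, the *pure table* $\pi(e)$ has entries $\pi_{i,e_i}=\prod_{l\ne i}|e_l-e_i|^{-1}$ and is zero elsewhere. The following is the only substantial result that we quote in proving Theorem 1.

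**Theorem (Eisenbud–Schreyer [ES], Boij–Söderberg [BS]).** The Betti table of any finitely generated graded module over a polynomial ring over a field is a nonnegative linear combination of pure tables.

Put $p_r(x)=x(x-2)\cdots(x-2r+2)$. Let $L_r$ be the linear functional on polynomials defined by $L_r(y^j)=(-1)^rp_r(j)$.

**Lemma 2.2.** Let $\beta$ be a nonnegative combination of pure tables, supported in $0\le j\le d$, and put $\Phi=\sum(-1)^i\beta_{ij}y^j$. Suppose that $\beta_{ij}=0$ whenever $i<r$ and $j\ne2i$. Then
$$L_r(\Phi)\ \ge\ p_r(d)\,\beta_{r,d}\ \ge\ 0.$$

*Proof.* Every pure table that occurs satisfies the same support conditions. So we may assume $\beta=\pi(e)$, with $e_s\le d$ and $e_i=2i$ for $i\le\min(s,r-1)$. Then
$$L_r(\Phi)=(-1)^{r+s}\sum_{i=0}^s\frac{p_r(e_i)}{\prod_{l\ne i}(e_i-e_l)}.$$

- If $s<r$, every $p_r(e_i)$ is zero, and $\beta_{r,d}=0$.
- If $s>r$, the sum is zero by Lagrange interpolation, since $\deg p_r<s$. Also $\beta_{r,d}=0$, since $e_r<e_s\le d$.
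- If $s=r$, then $L_r(\Phi)=p_r(e_r)\beta_{r,e_r}>0$. The number $p_r(d)\beta_{r,d}$ equals either this or zero. $\square$

Call a subspace system *halving* if $\dim V_F=2^{-|F|}\dim V$ for all $F\in\Delta$. In that case
$$\frac{\Phi(y)}{\dim V}\equiv y^d+\frac{f_0}2y^{d-1}(1-y)+\frac{f_1}4y^{d-2}(1-y)^2\pmod{(1-y)^3}.$$
Since $L_1(\Phi)=-\Phi'(1)$ and $L_2(\Phi)=\Phi''(1)-\Phi'(1)$, we obtain
$$L_1(\Phi)=\tfrac12(f_0-2d)\dim V,\qquad L_2(\Phi)=\tfrac12\gamma_2\dim V.\tag{2}$$

If $\Delta$ is a homology sphere, the homogeneous form of (1) is
$$\sum_Fa^{|F|}b^{d-|F|}=\sum_i\gamma_i\,(a(a+b))^i(2a+b)^{d-2i}.$$
Put $a=(1-y)/2$ and $b=y$. On polynomials in $x=y^2$, the functional $L_r$ is $(-2)^r(d/dx)^r$ evaluated at $x=1$. Hence
$$\frac{\Phi(y)}{\dim V}=\sum_i\gamma_i\Big(\frac{1-y^2}4\Big)^i,\qquad \frac{L_r(\Phi)}{\dim V}=\frac{r!}{2^r}\,\gamma_r.\tag{3}$$

*Remark.* The construction of [BHS] is the system with $V=K$ in which $V_F\ne0$ exactly when $F$ lies in the half-space. There shellability allows only the pure tables $\pi(0,1,\dots,s)$. Suitably normalized, their weights are the coefficients of the primitive Eulerian polynomial. For a halving system, the tables $\pi(0,2,\dots,2s)$ play the same role for the $\gamma$-vector.

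## 3. Clifford half-spaces and rigidity

Fix the field $k$. Let $\Gamma$ be a graph with vertex set $N$ and edge set $E$. Consider scalars $c_{vw}=c_{wv}$, for $v\ne w$, in an extension field $K$ of $k$. Call $c$ *admissible* if it vanishes on $E$. Call it *generic* if, in addition, its values on the non-edges are algebraically independent over $k$.

For admissible $c$, let $V=\mathrm{Cl}(c)$ be the $K$-algebra with generators $\epsilon_v$, $v\in N$, and relations
$$\epsilon_v^2=0,\qquad\epsilon_v\epsilon_w+\epsilon_w\epsilon_v=c_{vw}.$$
This is the Clifford algebra of the form $\sum_{v<w}c_{vw}x_vx_w$. In every characteristic, and for every total order on $N$, the ordered products $\epsilon_J$ with $J\subseteq N$ form a basis.

For a clique $F$ put $V_F=\epsilon_FV$. If $N$ is ordered with $F$ first, then for each $I\subseteq F$ the space $V_I$ has basis $\{\epsilon_J:J\supseteq I\}$. So the $V_F$ form a halving system on the clique complex. It also follows that the kernel of left multiplication by $\epsilon_v$ equals its image $V_v$.

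Suppose that $a,b\notin F$, that $F\cup a$ and $F\cup b$ are cliques, and that $c_{ab}\ne0$. Then
$$V_F=V_{F\cup a}\oplus V_{F\cup b}.\tag{4}$$
Indeed, $c_{ab}\epsilon_F=\epsilon_F\epsilon_a\epsilon_b+\epsilon_F\epsilon_b\epsilon_a$ shows that the two subspaces span $V_F$, and each has half its dimension.

A *compatible family* on $R\subseteq N$ is a family of functionals $\phi_v\in V_v^*$, $v\in R$, such that $\phi_v=\phi_w$ on $V_{vw}$ for every edge $vw$ in $R$. It *extends* if all the $\phi_v$ are restrictions of one $\phi\in V^*$.

**Definition.** The graph $\Gamma$ is *rigid* if, for generic $c$, every compatible family on $N$ extends. By duality, this says that $H_1(\emptyset)=0$. A set $R\subseteq N$ is *rigid* if the induced graph $\Gamma[R]$ is rigid.

We need a matrix form of this condition. For a finite-dimensional left $\mathrm{Cl}(c)$-module $U$, consider the complex
$$U^*\longrightarrow(U^*)^N\longrightarrow(U^*)^N\oplus(U^*)^E\tag{5}$$
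with maps
$$\phi\mapsto(\phi\epsilon_v)_v,\qquad(\psi_v)_v\mapsto\big((\psi_v\epsilon_v)_v,\ (\psi_v\epsilon_w+\psi_w\epsilon_v)_{vw}\big).$$
Suppose that $\ker\epsilon_v=\operatorname{im}\epsilon_v$ on $U$ for all $v$. Then $\psi_v=\phi_v\epsilon_v$ identifies the kernel of the second map with the compatible families on the spaces $\epsilon_vU$. So (5) is exact in the middle if and only if all these families extend.

This has two consequences.

- **Specialization.** For $U=\mathrm{Cl}(c)$, the matrices in (5) are polynomial in $c$, so their ranks are largest for generic $c$. Hence $\Gamma$ is rigid as soon as (5) is exact for one admissible $c$.
- **Restriction.** The algebra $V$ is a free left module over the subalgebra $\mathrm{Cl}(c|_R)$. Hence, for generic $c$, the set $R$ is rigid if and only if every compatible family on $R$ extends to $V$.

**Lemma 3.1.**

1. Cliques and nonadjacent pairs are rigid.
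2. If $R$ is rigid and $v$ is adjacent to two nonadjacent vertices of $R$, then $R\cup v$ is rigid.
3. If $R$ and $R'$ are rigid and share two nonadjacent vertices, then $R\cup R'$ is rigid.

*Proof.* For a clique $F$, use the basis with $F$ ordered first. Put $\phi(\epsilon_J)=\phi_v(\epsilon_J)$ for any $v\in J\cap F$, and put $\phi(\epsilon_J)=0$ if $J\cap F=\emptyset$. Compatibility makes this well defined. For a nonadjacent pair $a,b$, use $V=V_a\oplus V_b$.

In parts 2 and 3, call the nonadjacent vertices $a,b$. In part 2, an extension from $R$ agrees with $\phi_v$ on $V_{va}\oplus V_{vb}=V_v$. In part 3, the extensions from $R$ and from $R'$ agree on $V_a\oplus V_b=V$. $\square$

**Lemma 3.2.** Suppose that distinct vertices $u,v$ have two nonadjacent common neighbours $a,b$.

1. If $uv\notin E$ and $\Gamma+uv$ is rigid, then $\Gamma$ is rigid.
2. If $uv\in E$ and the contraction $\Gamma/uv$ is rigid, then $\Gamma$ is rigid.

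*Proof of part 1.* Take $c$ generic for $\Gamma+uv$. It is admissible for $\Gamma$. In a compatible family for $\Gamma$, both $\phi_u$ and $\phi_v$ agree with $\phi_a$ on $V_{uva}$ and with $\phi_b$ on $V_{uvb}$. By (4) they agree with each other on $V_{uv}$. So the family is compatible for $\Gamma+uv$, and it extends. Now apply specialization.

*Proof of part 2.* Let $\rho$ be the contraction map, and let $w=\rho(u)=\rho(v)$. Take $c'$ generic for $\Gamma/uv$. Put $c_{uv}=0$, and put $c_{xy}=c'_{\rho(x)\rho(y)}$ for all other pairs. Then $c$ is admissible for $\Gamma$.

In $\mathrm{Cl}(c)$, the element $\eta=\epsilon_u-\epsilon_v$ has square zero and anticommutes with every generator. So $\mathrm{Cl}(c)\eta$ is a two-sided ideal, and the quotient by it is $U=\mathrm{Cl}(c')$. Right multiplication by $\eta$ induces a surjection of left modules $U\to\mathrm{Cl}(c)\eta$, which is bijective by dimension count. Thus $\mathrm{Cl}(c)$ is an extension of $U$ by $U$. The complex (5) is an exact functor of the module, so it suffices to prove that (5) is exact for $U$.

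On $U$, both $\epsilon_u$ and $\epsilon_v$ act as $\epsilon_w$. In a compatible family for $\Gamma$, the functionals $\phi_u,\phi_v\in U_w^*$ agree on $U_{wa}\oplus U_{wb}=U_w$. So the family descends to a compatible family for $\Gamma/uv$, and it extends. Now apply specialization. $\square$

## 4. Flag pseudomanifolds are rigid

A *square* is an induced 4-cycle, and a *cell* is a triangle or a square. The boundary of a cell is the sum of its edges over $\mathbb F_2$. A *2-cycle* is an $\mathbb F_2$-linear combination of cells with zero boundary. It is *supported on* $R$ if all its cells lie in $R$. The use of $\mathbb F_2$ here is unrelated to the field $k$.

**Proposition 4.1.** Every 2-cycle $z$ of a graph $\Gamma$ can be written as $z=\sum_Rz_R$, where $R$ runs over the maximal rigid sets and $z_R$ is a 2-cycle supported on $R$. A square that does not occur in $z$ occurs in no $z_R$.

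*Proof.* By Lemma 3.1(3), a square lies in at most one maximal rigid set. So the second assertion follows from the first.

We prove the first by lexicographic induction on the number of vertices and the number of non-edges. We may assume that $\Gamma$ is not rigid. By induction, it suffices to write $z$ as a sum of 2-cycles, each supported on a rigid set or on a proper subset of $N$. In Cases 1 and 2, $T$ denotes the set of common neighbours of $u$ and $v$.

**Case 1: $\Gamma$ has a square.** Let $u,v$ be opposite vertices of a square. By Lemma 3.2(1), the graph $\Gamma'=\Gamma+uv$ is not rigid.

The graphs $\Gamma$ and $\Gamma'$ have the same cells, apart from those containing both $u$ and $v$. In $\Gamma$, such a cell is a square $uxvy$ with $x,y\in T$. Replace each such square in $z$ by $uvx+uvy$. This gives a 2-cycle $z'$ of $\Gamma'$ in which no square contains both $u$ and $v$.

By induction $z'=\sum z'_R$, where every $R$ is a proper subset of $N$ and no square of any $z'_R$ contains both $u$ and $v$. The edge $uv$ cancels in $\partial z'_R$, so $z'_R$ has an even number of triangles $uvx$. Pair these triangles. Replace a pair $uvx+uvy$ by the square $uxvy$ if $xy\notin E$, and by $uxy+vxy$ if $xy\in E$. These replacements preserve boundaries, so they produce a 2-cycle $z_R$ of $\Gamma$ supported on $R$.

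All our changes involved only cells inside $T\cup\{u,v\}$. So $z-\sum z_R$ is a 2-cycle supported on that set, which is rigid by Lemma 3.1(1) and (2).

**Case 2: $\Gamma$ has no square, and some edge $uv$ has two nonadjacent common neighbours.** By Lemma 3.2(2), the graph $\Gamma'=\Gamma/uv$ is not rigid. The contraction $\rho$ induces a chain map $\rho_*$ of clique complexes. By induction $\rho_*z=\sum z'_R$, where each $R$ is a proper set of vertices of $\Gamma'$ and each $z'_R$ consists of triangles.

Every triangle of $\Gamma'$ is the image of a triangle of $\Gamma$. Indeed, if $\rho(u)xy$ had no lift, then $\{u,v,x,y\}$ would be a square of $\Gamma$. So we can lift $z'_R$ to a sum of triangles in $\rho^{-1}(R)$.

The boundary of this lift is killed by $\rho_*$. It is therefore a sum of terms $ux+vx$ with $x\in T$, and possibly $uv$, all lying in $\rho^{-1}(R)$. Add the corresponding triangles $uvx$ to the lift, and call the result $z_R$. Then $\partial z_R$ is a multiple of the single edge $uv$, so it is zero because $\partial^2=0$. Thus $z_R$ is a 2-cycle supported on the proper subset $\rho^{-1}(R)$, and $\rho_*z_R=z'_R$.

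The 2-cycle $\kappa=z-\sum z_R$ is killed by $\rho_*$. It therefore consists of triangles $uvx$ and pairs $uxy+vxy$, so it is supported on $T\cup\{u,v\}$. The clique complex of this set is a cone with apex $u$. Hence $\kappa$ is a sum of boundaries of 4-cliques, and cliques are rigid.

**Case 3: neither case applies.** Then all cells are triangles, and each edge lies in a unique maximal clique. Group the triangles of $z$ by maximal clique. Different groups share no edge, so each group is a 2-cycle supported on a clique. $\square$

We use two elementary facts about a flag normal pseudomanifold. First, the link of a face is an induced subcomplex and is again a flag normal pseudomanifold. Second, the link of any non-facet contains two nonadjacent vertices: take the two vertices that complete a $(d-2)$-face containing it to facets.

**Theorem 4.2.** The graph of a flag normal $(d-1)$-pseudomanifold is rigid if $d\ge3$. If $d\ge4$, the closed neighbourhood of every vertex is also rigid.

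*Proof.* For $d=3$, the complex is a connected closed surface. Apply Proposition 4.1 to the sum $z$ of all its triangles. Some $z_R$ is nonzero, and it contains no squares. By flagness it is a simplicial 2-cycle of the surface, so it equals $z$. Hence $R=N$.

Let $d\ge4$. Vertex links are rigid by induction, so closed neighbourhoods are rigid by Lemma 3.1(2). The closed neighbourhoods of two adjacent vertices share two nonadjacent vertices, taken from the link of the edge. The graph is connected, so repeated use of Lemma 3.1(3) shows that it is rigid. $\square$

## 5. Proofs of Theorem 1 and Corollary 2

Let $\Delta$ be a flag normal $(d-1)$-pseudomanifold with the generic halving system of Section 3. Let $G\in\Delta$ and $j=d-|G|$.

By (4), $H_0(G)=0$ for $j\ge1$. We have $H_1(G)=0$ trivially for $j=0$, and by (4) for $j=1$.

Now let $j\ge3$, and let $R$ be the vertex set of $\operatorname{lk}G$. Order $N$ with $R$ first and $G$ next. The generators indexed by $R$ anticommute with those indexed by $G$. So $V_G$ is a free left $\mathrm{Cl}(c|_R)$-module, with basis $\epsilon_G\epsilon_I$ for $I\subseteq N\setminus(R\cup G)$. Moreover $V_{G\cup J}=\epsilon_JV_G$ for $J\in\operatorname{lk}G$. Hence $C_*(G)$ is a direct sum of copies of the complex $C_*(\emptyset)$ for the generic system of $\operatorname{lk}G$. Theorem 4.2 gives $H_1(G)=0$.

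Thus $\beta_{0j}=0$ for $j\ne0$, and $\beta_{1j}=0$ for $j\ne2$. By Lemma 2.1 and the Boij–Söderberg theorem, Lemma 2.2 applies with $r=1$ and with $r=2$. By (2), it gives
$$f_0\ge2d,\qquad \gamma_2\ \ge\ 2d(d-2)\,\frac{\dim H_2(\emptyset)}{\dim V}\ \ge\ 0.\tag{6}$$

The inequality in Theorem 1 now follows from the next lemma.

**Lemma 5.1.** If $d\ge4$, then $\dim H_2(\emptyset)\ge\dim V\cdot\dim_kH_1(\Delta;k)$.

*Proof.* Restriction of functionals maps simplicial cochains with values in $V^*$ to the dual of the complex $C_*(\emptyset)$. It suffices to show that the induced map $H^1(\Delta;V^*)\to H_2(\emptyset)^*$ is injective.

Let $\omega$ be a 1-cocycle whose class maps to zero, and put $\omega_{xx}=0$. There are functionals $\phi_v\in V_v^*$ with $\omega_{vw}=\phi_w-\phi_v$ on $V_{vw}$ for every oriented edge $vw$.

Fix a vertex $x$. By flagness, $\omega_{vw}=\omega_{xw}-\omega_{xv}$ for every edge $vw$ in the closed neighbourhood of $x$. So the functionals $\phi_v-\omega_{xv}|_{V_v}$ form a compatible family on that neighbourhood. By Theorem 4.2 they extend to some $\psi_x\in V^*$.

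Let $xx'$ be an edge, and let $a$ be a common neighbour of $x$ and $x'$. On $V_a$ we have
$$\psi_{x'}-\psi_x=\omega_{xa}-\omega_{x'a}=\omega_{xx'}.$$
The edge has two nonadjacent common neighbours, so by (4) this identity holds on all of $V$. Hence $\omega$ is a coboundary. $\square$

**Sharpness.** The spheres $J(d,n)$ have $\gamma_2=0$. For $b\ge1$, take the one whose cycle has length $4b$, and mark $2b$ alternate vertices of the cycle. The marked vertices are pairwise nonadjacent, and their links are octahedral spheres.

Subdividing an edge at a marked vertex increases $f_0$ by $1$ and $f_1$ by $2d-3$. It preserves flagness, the value $\gamma_2=0$, and the octahedral links of all marked vertices. Subdividing all edges at a marked vertex in turn moves it one step farther from every other old vertex. So we can make the marked vertices arbitrarily far apart.

Now pair the marked vertices. For each pair, delete both vertices and identify their links. The links are induced and far apart, so the result is a flag manifold. It is a connected sum of $b$ bundles over the circle with fibre $S^{d-2}$, so its first Betti number is $b$. Each identification lowers $f_0$ by $2d$ and $f_1$ by $2d(d-1)$, and hence raises $\gamma_2$ by $2d(d-2)$. This completes the proof of Theorem 1. $\square$

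**Proof of Corollary 2.** We use the McMullen–Perles–Walkup reduction, as in [N]. By (6), $n\ge2d$ and $f_1(\Delta)\ge f_1(J(d,n))$. Induct on $d$; the cases $d=2$ and $i=0$ are trivial.

We have $f_{i-1}(J(d-1,m))=\lambda m+\mu$ for constants $\lambda\ge0$ and $\mu$ independent of $m$. By induction,
$$(i+1)f_i(\Delta)=\sum_vf_{i-1}(\operatorname{lk}v)\ \ge\ 2\lambda f_1(\Delta)+\mu n\ \ge\ 2\lambda f_1(J(d,n))+\mu n.$$
Every vertex link of $J(d,n)$ is some $J(d-1,m)$. So the last expression equals $(i+1)f_i(J(d,n))$. $\square$

## 6. Proof of Theorem 3

The group $W=W_\Delta$ is generated by involutions $s_v$, which commute along the edges of $\Delta$. It is residually finite, and $[W,W]$ is torsion-free with quotient $(\mathbb Z/2)^N$. Choose a descending chain of finite-index normal subgroups $Q_m$ of $W$, contained in $[W,W]$ and with trivial intersection. Put
$$V=\mathbb Q[W/Q_m],\qquad V_F=\prod_{v\in F}(1-s_v)\,V.$$
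Each group $W_F=(\mathbb Z/2)^F$ embeds in $W/Q_m$, so this is a halving system.

Let $G\in\Delta$ and $L=\operatorname{lk}G$. Passing to the abelianization shows that $Q_m\cap(W_G\times W_L)=Q_m\cap W_L$. Hence $V_G$ is a free module over $\mathbb Q[W_L/(Q_m\cap W_L)]$.

It follows that $C_*(G)$ is a direct sum of copies of the cellular chain complex of the Davis complex of $W_L$ modulo $Q_m\cap W_L$. Explicitly, the oriented cube with vertex set $W_Jg$ corresponds to $\prod_{v\in J}(1-s_v)g$.

Lück's approximation theorem [L] states that, along such a chain, the rational Betti numbers of the quotients divided by the index converge to the $L^2$-Betti numbers. Thus $\dim H_i(G)/\dim V_G\to b_i^{(2)}(W_L)$. So the tables $\beta/\dim V$ converge to
$$\beta^{(2)}_{ij}=\sum_{|G|=d-j}2^{-|G|}\,b_i^{(2)}(W_{\operatorname{lk}G}).$$

Only finitely many pure tables are supported in $0\le j\le d$. The cone they generate is therefore closed, and so it contains $\beta^{(2)}$. The polynomial $\Phi/\dim V$ does not depend on $m$. By hypothesis, Lemma 2.2 applies to $\beta^{(2)}$, and (3) gives $\gamma_r\ge0$. $\square$

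## 7. Proof of Theorem 4

For an arrangement, its own half-spaces supply square-zero operators. The argument is independent of Sections 2–6.

Let $A$ be a finite-dimensional commutative graded $\mathbb R$-algebra, and let $\mathcal K_A\subseteq A^1$ be a nonempty open convex cone. A *Lefschetz module of degree $d$* is a finite-dimensional graded $A$-module $M$ with an invariant symmetric form that satisfies Poincaré duality in degree $d$, and satisfies hard Lefschetz and the Hodge–Riemann relations for every element of $\mathcal K_A$.

We use the following result from the preprint of Amini, Huh and Larson.

**Theorem ([AHL, §1]).** Let $M$ be a Lefschetz module of degree $d$. Let $B\subseteq A$ be a subalgebra generated by elements of $\overline{\mathcal K}_A$, and let $\mathcal K_B$ be the interior of $\overline{\mathcal K}_A\cap B^1$ in $B^1$. Then $M\cong\bigoplus_{j=0}^{2d}\mathrm{Gr}_j$ as graded $B$-modules. The direct sum carries an $A$-module structure $*$ in which $A^1$ raises degree by one and maps $\mathrm{Gr}_j$ to $\mathrm{Gr}_{j+2}$. For $\eta\in\mathcal K_A+B^1$ and $0\le j\le d$:

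- the map $\eta^{d-j}*:\mathrm{Gr}_j\to\mathrm{Gr}_{2d-j}$ is bijective;
- the kernel of $\eta^{d-j+1}*$ on $\mathrm{Gr}_j$ is a Lefschetz module of degree $j$ over $(B,\mathcal K_B)$.

Let $A_m=\mathbb R[\ell_1,\dots,\ell_m]/(\ell_1^2,\dots,\ell_m^2)$, with the positive orthant as its cone.

**Lemma 7.1.** The Hilbert series $h_M(t)$ of a Lefschetz module of degree $d$ over $A_m$ is a nonnegative combination of the polynomials $t^i(1+t)^{d-2i}$.

*Proof.* For $m=1$, hard Lefschetz and $\ell_1^2=0$ force $M^i=0$ unless $|d-2i|\le1$. The claim then follows from Poincaré duality.

For $m>1$, take $B=A_{m-1}$ and $\eta=\ell_m$. Since $\eta^2=0$, only $\mathrm{Gr}_{d-1}$, $\mathrm{Gr}_d$ and $\mathrm{Gr}_{d+1}$ can be nonzero. The first two are therefore Lefschetz modules over $A_{m-1}$, of degrees $d-1$ and $d$. Moreover,
$$h_M=(1+t)\,h_{\mathrm{Gr}_{d-1}}+h_{\mathrm{Gr}_d}.$$
Induction on $m$ finishes the proof. $\square$

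Let the linear forms $\alpha_1,\dots,\alpha_m$ define an essential simplicial arrangement in $\mathbb R^d$. Its fan is the normal fan of a simple zonotope. Let $M$ be the algebra of continuous piecewise polynomial functions on the fan, modulo the ideal generated by the linear functions.

The Hilbert series of $M$ is the $h$-polynomial of the sphere of the arrangement. By McMullen [M], $M$ is a Lefschetz module of degree $d$ for the cone of strictly convex piecewise linear functions.

Put $\ell_i=\max(\alpha_i,0)$. Then $\ell_i^2=\alpha_i\ell_i=0$ in $M$, and every positive combination of the $\ell_i$ is strictly convex on the fan. So $M$ is a Lefschetz module over $A_m$, and Lemma 7.1 proves Theorem 4. $\square$
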